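# Laws of symmetric groups have superlinear length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nontrivial law of the symmetric group $S_n$ has length at least $n^{25/24-o(1)}$. Equivalently, every nontrivial element of length $L$ in a free group lies outside a subgroup of index at most $L^{24/25+o(1)}$. The best previous bounds were linear.

## 1. Introduction

Let $F$ be the free group on $a,b$. A nontrivial $w\in F$ is a *law* of a group $G$ if $w(g,h)=1$ for all $g,h\in G$. Let $\alpha(n)$ be the length of the shortest law of $S_n$. For $w\ne1$ put
$$D(w)=\min\{[F:F']: F'\le F,\ w\notin F'\}.$$
Passing between subgroups and coset actions shows that $w$ is a law of $S_n$ if and only if $D(w)>n$.

**Previous results.** Buskin [4] proved $D(w)\le |w|/2+2$, so that $\alpha(n)\ge 2n-O(1)$. In July 2026, Beker, Milićević and Mrazović [1] improved this to
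$$D(w)\le \tfrac25|w|+O(1),\qquad \alpha(n)\ge\tfrac52n-O(1).$$
These are the best bounds known to me, and [1] records as an open problem whether $\alpha(n)$ is superlinear. In the other direction, Kozma and Thom [6] proved $\alpha(n)\le\exp(O(\log^4n\log\log n))$. For the special laws $u=v$ with $u,v$ positive words, Robson [9] proved a quadratic lower bound.

**New result.** We settle the superlinearity problem, with a polynomial gain.

**Theorem 1.** *There are absolute constants $C,c>0$ such that every reduced word $w\in F$ of length $L\ge2$ satisfies*
$$D(w)\le C\,L^{24/25}(\log L)^4,$$
*and, for every $n\ge2$,*
$$\alpha(n)\ge c\,\frac{n^{25/24}}{(\log n)^5}.$$

**Corollary 2.** *Every nontrivial law of $S_n$, in any number of variables, has length at least $c'n^{25/24}/(\log n)^6$, where $c'>0$ is absolute.*

I have not tried to optimize the exponent.

**Method and credits.** The arithmetic input is Bou-Rabee's method for quantifying residual finiteness [2]. A nonzero integer cannot be divisible by too many small numbers. Hence an integer $u$ survives modulo a number of size $O(\log|u|)$, and a short word in $\mathrm{SL}_2(\mathbb Z)$ survives modulo most primes of moderate size. Applied to the whole of $w$, this gives only $D(w)=O(L)$. We apply it to pieces of $w$ instead.

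The highly periodic parts of $w$ are wrapped around short cycles, using the bound for integers. The other parts are placed at random in one common congruence graph, where they overlap heavily. The main new step (Section 4) constructs a cyclic cover of that graph in which the ends of these paths lie on different sheets from their middles. The end edges are then traversed only once, so the paths can be spliced together.

The use of once-traversed edges, of gluing, and of least non-divisors for powers of a generator appears in [1], building on [4]. Treating periodic and aperiodic subwords separately is familiar from Robson [8]. We also use Stallings' folded graphs [11] and randomized rounding [7].

All implied constants below are absolute.

## 2. Preliminaries

Fix a reduced word $w=w_1\cdots w_L$. An *interval* is a set of consecutive positions in $[1,L]$, and $w_I$ denotes the subword on the interval $I$.

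### Graphs and splicing

A *graph* is a directed graph whose edges are labelled $a$ or $b$. Loops and multiple edges are allowed. A step along an edge labelled $s$ reads $s$ if it goes forwards and $s^{-1}$ if it goes backwards. A graph is *folded* if no two different steps from one vertex read the same letter.

In a finite folded graph, the edges of each label define a partial injection of the vertex set, which extends to a permutation. Taking a point stabilizer gives:

$(\ast)$ *If $w$ is read along a non-closed path in a folded graph with $m$ vertices, then $D(w)\le m$.*

Given a family of paths, call a step of one of them *private* if its edge is traversed exactly once by the whole family, counting both directions.

**Lemma 3 (splicing).** *Let $1\le t_1<\dots<t_r\le L$ be positions, called cuts, with $r\ge1$. Put*
$$I_0=[1,t_1],\qquad I_j=[t_j,t_{j+1}]\quad(0<j<r),\qquad I_r=[t_r,L].$$
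*Suppose a folded graph with $m$ vertices contains paths $\gamma_j$ reading $w_{I_j}$, for $0\le j\le r$, such that:*

1. *the $2r$ steps corresponding to cuts are private;*
2. *the initial vertex of $\gamma_0$ differs from the terminal vertex of $\gamma_r$.*

*Then $D(w)\le m$.*

*Proof.* Let the last step of $\gamma_{j-1}$ be $x_j\to y_j$, and let the first step of $\gamma_j$ be $x'_j\to y'_j$. Both read $w_{t_j}$. Delete their two edges, and insert one edge giving a step $x_j\to y'_j$ that reads $w_{t_j}$. Do this for every $j$.

The $2r$ deleted edges are distinct, and each end of a new edge takes the place of an end of a deleted edge. So the graph remains folded. By privacy, all other steps of the paths survive. Together with the new steps, they form a path reading $w$ from the initial vertex of $\gamma_0$ to the terminal vertex of $\gamma_r$. Apply $(\ast)$. ∎

### Arithmetic input

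By Sanov's theorem [10], the assignment
$$a\mapsto\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad b\mapsto\begin{pmatrix}1&0\\2&1\end{pmatrix}$$
embeds $F$ in $\mathrm{SL}_2(\mathbb Z)$. Thus $F$ acts on the right on $\mathbb P^1(\mathbb F_p)$ for each prime $p$. We use the argument of [2] in the following form.

**Lemma 4.**

(a) *For $L\ge2$, every integer $1\le u\le L$ has a positive non-divisor $q=O(\log L)$.*

(b) *Let $N\ge2$. Choose a prime $p\in(N,2N]$ uniformly, and then $x\in\mathbb P^1(\mathbb F_p)$ uniformly. There is an absolute $C_0$ such that every $1\ne g\in F$ satisfies $\Pr(xg=x)\le C_0|g|/N$.*

*Proof.* (a) If $q$ is the least non-divisor of $u$, then $\operatorname{lcm}(1,\dots,q-1)\le u$. By the prime number theorem, $\log\operatorname{lcm}(1,\dots,q-1)\sim q$.

(b) Since $F$ is torsion-free, the matrix of $g$ is not $\pm I$. It therefore has a nonzero off-diagonal entry, of absolute value at most $3^{|g|}$. At most $|g|\log3/\log N$ primes exceeding $N$ divide this entry, whereas $(N,2N]$ contains $\Omega(N/\log N)$ primes. For every other prime the matrix is non-scalar modulo $p$, so it fixes at most two of the $p+1$ points. ∎

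### Standard tools

The Fine–Wilf theorem [5] implies that a word with periods $\pi,\pi'$ and length at least $\pi+\pi'$ has period $\gcd(\pi,\pi')$.

We also use two tail bounds [3, Chapter 2].

* **Hoeffding.** If the $\sigma_j$ are independent uniform signs and $\sum c_j^2\le V$, then $\Pr(|\sum\sigma_jc_j|>y)\le2e^{-y^2/(2V)}$.
* **Bernstein.** If the $\xi_j$ are independent and centred, $|\xi_j|\le1$, and $\sum\operatorname{Var}\xi_j\le W$, then $\Pr(|\sum\xi_j|>y)\le2e^{-y^2/(2W+2y/3)}$.

## 3. Wrapping the periodic parts

For a nonempty interval $I$, let $\operatorname{per}(I)$ be the least $\pi\ge1$ such that $w_t=w_{t+\pi}$ whenever $t,t+\pi\in I$. Thus $\operatorname{per}(I)\le|I|$.

Fix an integer $K\ge2$. Call $I$ *repetitive* if $|I|\ge K\operatorname{per}(I)$. Call a position *free* if it lies in no repetitive interval.

**Lemma 5.** *Let $I$ be a nonempty interval containing $f$ free positions. Suppose that its first position is free or equals $1$, and that its last position is free or equals $L$. Then $w_I$ is read along a non-closed path in a folded graph with at most*
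$$2f+O\!\left(\frac{|I|\log L}{K}\right)$$
*vertices, in such a way that every step at a free position is private.*

*Proof.* Let $\gamma$ be a path reading $w_I$ in the Cayley tree of $F$. It is a geodesic, and we identify its edges with the positions of $I$. By the hypothesis on the endpoints, every repetitive interval meeting $I$ is contained in $I$.

**Periodic lines.** Let $J\subseteq I$ be repetitive, with $\pi=\operatorname{per}(J)$, and let $v$ consist of its first $\pi$ letters. Since $K\ge2$, the word $v^2$ is reduced. So $J$ extends to a bi-infinite line in the tree reading $\cdots vvv\cdots$. This line meets $\gamma$ in a segment that has period $\pi$ and at least $K\pi$ edges. In particular, the line contains no free edge.

Choose a minimal family $A_1,\dots,A_m$ of such lines covering the non-free edges of $\gamma$. Let $\pi_i$ be their periods, and put $J_i=A_i\cap\gamma$. No $J_i$ contains another, so we may number them from left to right.

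If $j\ge i+2$, then $J_i$ and $J_j$ have no common vertex, since otherwise $J_{i+1}\subseteq J_i\cup J_j$. Hence each edge lies in at most two of the $J_i$, and
$$\sum_i\pi_i\le 2|I|/K. \tag{1}$$

Suppose $A_i$ meets $A_j$, where $i\ne j$. Three pairwise intersecting subtrees of a tree have a common vertex, so $J_i$ meets $J_j$. Thus $|i-j|=1$. Since $J_j\not\subseteq J_i$, the intersection $A_i\cap A_j$ contains an endpoint of $J_i$.

Moreover, $A_i\cap A_j$ has fewer than $\pi_i+\pi_j$ edges. Otherwise, by Fine–Wilf, both lines would be the continuation of their common segment with period $\gcd(\pi_i,\pi_j)$, and they would coincide.

**Cycle lengths.** Let $Y=\gamma\cup\bigcup_iA_i$. Call a vertex of $Y$ *special* if it is an endpoint of $\gamma$, is an endpoint of a free edge, or lies on two of the lines. A non-special vertex lies on exactly one line, and its only edges in $Y$ are its two edges on that line.

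Put $d_i=\pi_{i-1}+\pi_i+\pi_{i+1}$, with $\pi_0=\pi_{m+1}=0$. By the preceding paragraphs, every special vertex on $A_i$ is within distance $d_i$ of an endpoint of $J_i$. So the distance between two distinct special vertices on $A_i$ belongs to
$$[1,2d_i]\ \cup\ \bigl[\,|J_i|-2d_i,\ |J_i|+2d_i\,\bigr].$$

Choose a multiple $\mu_i$ of $\pi_i$ with $4d_i<\mu_i\le5d_i$. At most one multiple of $\mu_i$ occurs as such a distance. If none does, put $c_i=\mu_i$. If $u\mu_i$ does, then $1\le u\le L$, and we put $c_i=q\mu_i$ with $q\nmid u$ given by Lemma 4(a).

In both cases $\pi_i\mid c_i$ and $c_i=O(d_i\log L)$. No two distinct special vertices on $A_i$ are at a distance divisible by $c_i$.

**The quotient.** For each $i$, identify vertices, and likewise edges, of $A_i$ that differ by a translation along $A_i$ through a multiple of $c_i$. These identifications preserve labels and directions. Let $\Gamma$ be the resulting quotient of $Y$.

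Distinct special vertices are not identified. Indeed, in a shortest chain of identifications between distinct special vertices, every intermediate vertex is non-special and so lies on only one line. The whole chain then runs along a single $A_i$, contrary to the choice of $c_i$.

In each class of vertices choose a representative $x_0$, taking the special vertex if there is one. Any other member $x$ is non-special. By the same chain argument, $x$ is a translate of $x_0$ by a multiple of $c_i$ along the unique line $A_i$ through $x$. Hence every step from $x$ is identified with a step from $x_0$. Since $Y$ is folded, so is $\Gamma$.

The endpoints of $\gamma$ are special, so its image is not closed. Free edges are not identified with any other edge, so their steps are private. Finally, $\Gamma$ has at most $2f+\sum_ic_i$ vertices, and (1) gives the stated bound. ∎

## 4. Packing the remaining parts

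From now on $L$ is sufficiently large. Terms $o(1)$ tend to zero as $L\to\infty$, uniformly in all other data. Set
$$\tau=\lceil\log L\rceil,\qquad K=\bigl\lceil(L/\tau^{10})^{1/25}\bigr\rceil,$$
$$R=K^5\tau^3,\qquad \ell=K^2R,\qquad N=\ell^3\tau=K^{21}\tau^{10},\qquad H=K^3\tau^2.$$
Then
$$\ell\le L\le NK^4=O(L). \tag{2}$$
Free positions are defined using this value of $K$.

A *piece* is an interval $P$ with $|P|\le\ell$, together with the following data:

* a partition into consecutive intervals $P^-,P^0,P^+$, where $|P^\pm|\le KR$ and $P^0$ may be empty;
* a set $M$ of *marked* positions, consisting of $R$ free positions of $P^-$ and $R$ free positions of $P^+$, and including the first and last positions of $P$.

**Proposition 6.** *Let $P_1,\dots,P_k$ be disjoint pieces, where $1\le k\le K^2N/R$. There is a folded graph with at most $60NH$ vertices in which at least $k/2$ of the words $w_{P_i}$ are read along a family of paths whose first and last steps are all private.*

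The pieces may have total length $NK^4$, while the graph has only $O(NK^3\tau^2)$ vertices. This is the source of the power saving.

*Proof.* Let $M_i$ be the marked set of $P_i$. We use repeatedly that $kR/N\le K^2$.

**Step 1: random placement.** Choose a prime $p\in(N,2N]$ uniformly. Let $X$ be the folded graph on $\mathbb P^1(\mathbb F_p)$ with an edge $(x,s)$ from $x$ to $xs$ for each vertex $x$ and each $s\in\{a,b\}$. Given $p$, choose independent uniform vertices $x_1,\dots,x_k$. Let $\gamma_i$ be the path from $x_i$ reading $w_{P_i}$.

For $t\in P_i$, write $w_t=s_t^{\varepsilon_t}$ with $s_t\in\{a,b\}$ and $\varepsilon_t=\pm1$. Let $e_t$ be the edge used by $\gamma_i$ at position $t$. In the Cayley tree, the path from $1$ reading $w_{P_i}$ uses at position $t$ an edge $(g_t,s_t)$, directed from $g_t$ to $g_ts_t$. For a fixed piece these tree edges are distinct. We have
$$|g_t|\le\ell,\qquad e_t=(x_ig_t,s_t).$$

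Put $\eta=4C_0\ell/N$, so that $\eta\ell^2=O(1/\tau)$. By Lemma 4(b),
$$\Pr(x_ig=x_ig')\le\eta\qquad\text{if }g\ne g'\text{ and }|g|,|g'|\le2\ell. \tag{3}$$
In particular, $\Pr(e_t=e_{t'})\le\eta$ for distinct positions $t,t'$ of one piece. So the event $\mathcal S_i$ that $\gamma_i$ repeats no edge has probability $1-o(1)$.

Also, for $t\in P_i$, conditionally on $p$ and on all $x_j$ with $j\ne i$,
$$e_t\text{ equals any prescribed edge with probability at most }1/N. \tag{4}$$

**Step 2: overlaps.** For $j\ne i$ put
$$Z_{ij}=\#\{(t,u)\in P_i\times M_j:e_t=e_u\},\qquad V_i=\sum_{j\ne i}Z_{ij}^2.$$
We claim that
$$\mathbb E V_i=O(R^2/\tau^2). \tag{5}$$

Expand $\mathbb EZ_{ij}^2$ as the sum of $\Pr(e_t=e_u,\ e_{t'}=e_{u'})$ over $t,t'\in P_i$ and $u,u'\in M_j$. Only quadruples with $s_t=s_u$ and $s_{t'}=s_{u'}$ contribute. For these, the event is
$$x_j=x_ig=x_ig',\qquad\text{where } g=g_tg_u^{-1},\quad g'=g_{t'}g_{u'}^{-1}.$$

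If $g\ne g'$, its probability is at most $\eta/N$ by (3). Such quadruples contribute at most $4R^2\ell^2\eta/N=O(R^2/N)$ in total.

If $g=g'$, its probability is at most $1/N$, and we count the quadruples. Fix $u,u'$, and let $U$ be the interval with these endpoints. Left multiplication by $g$ is a label-preserving automorphism of the tree. It carries the edges at $u,u'$ to the edges at $t,t'$, and hence carries the segment they span to the corresponding segment. So $(t,t')$ is determined by an occurrence of $w_U$ or $w_U^{-1}$ in $w_{P_i}$.

Distinct occurrences of $w_U$ start at least $\operatorname{per}(U)$ apart, and $|U|\ge\operatorname{per}(U)$. There are therefore at most $\ell/\operatorname{per}(U)$ of them. The same holds for $w_U^{-1}$. Since $U$ contains a free position, $\operatorname{per}(U)>|U|/K$. Thus the number of quadruples with $g=g'$ is at most
$$\sum_{u,u'\in M_j}\frac{2K\ell}{|u-u'|+1}=O(RK\ell\tau).$$

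Consequently $\mathbb EZ_{ij}^2=O(RK\ell\tau/N)$. Summing over $j$ gives
$$\mathbb EV_i=O(K^3\ell\tau)=O(K^5R\tau)=O(R^2/\tau^2),$$
which is (5).

**Step 3: integer edge weights.** Choose independent uniform signs $\sigma_1,\dots,\sigma_k$, independently of the placement. Put $\theta=10H/R$, and define functions on the edges of $X$ by
$$h_j=\sum_{u\in M_j}\varepsilon_u\mathbf 1_{e_u},\qquad \psi=\theta\sum_{j=1}^k\sigma_jh_j.$$
Given all previous choices, round each $\psi(e)$ independently to an integer $\phi(e)\in\{\lfloor\psi(e)\rfloor,\lceil\psi(e)\rceil\}$ with mean $\psi(e)$. The variance of this rounding is at most the distance from $\psi(e)$ to $\mathbb Z$, hence at most $|\psi(e)|$.

For a function $f$ on edges and an interval $J\subseteq P_i$, write
$$f[J]=\sum_{t\in J}\varepsilon_tf(e_t).$$
Call $i$ *accurate* if $\mathcal S_i$ holds and
$$\Bigl|\phi[J]-\sigma_i\theta\,|J\cap M_i|\Bigr|\le H\qquad\text{for every interval }J\subseteq P_i. \tag{6}$$
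We show that each $i$ is accurate with probability $1-o(1)$.

On $\mathcal S_i$ we have $h_i[J]=|J\cap M_i|$, and so
$$\phi[J]-\sigma_i\theta\,|J\cap M_i|=\theta\sum_{j\ne i}\sigma_jh_j[J]+(\phi-\psi)[J]. \tag{7}$$
It suffices to bound each term on the right by $H/2$, simultaneously for the at most $\ell^2\le e^{2\tau}$ nonempty intervals $J\subseteq P_i$.

*The first term.* By (5) and Markov's inequality, $V_i\le R^2/\tau^{3/2}$ with probability $1-o(1)$. Condition on such a placement. We have $|h_j[J]|\le Z_{ij}$, so Hoeffding's inequality gives
$$\Pr\Bigl(\Bigl|\sum_{j\ne i}\sigma_jh_j[J]\Bigr|>R/20\Bigr)\le2e^{-\tau^{3/2}/800}.$$
Since $\theta R/20=H/2$, a union bound over $J$ leaves failure probability $o(1)$.

*The second term.* For $t\in P_i$ and $j\ne i$, (3) and (4) give the unconditional estimate
$$\mathbb E\,h_j(e_t)^2\le\sum_{u,u'\in M_j}\Pr(e_u=e_{u'}=e_t)\le\frac{2R+4R^2\eta}{N}\le\frac{3R}{N}.$$
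The signs are independent of each other and of the placement. So Cauchy–Schwarz gives
$$\mathbb E\Bigl|\sum_{j\ne i}\sigma_jh_j(e_t)\Bigr|\le\sqrt{3kR/N}\le2K.$$

Put $W_i=\sum_{t\in P_i}|\psi(e_t)|$. On $\mathcal S_i$ we have $|h_i(e_t)|\le1$, so
$$\mathbb E[W_i\mathbf 1_{\mathcal S_i}]\le3K\theta\ell=30K^3H=30H^2/\tau^2.$$
Hence, with probability $1-o(1)$, both $\mathcal S_i$ and $W_i\le H^2/\tau^{3/2}$ hold.

Condition on such a placement and choice of signs. The edges of $\gamma_i$ are distinct. Therefore $(\phi-\psi)[J]$ is a sum of independent centred variables, each bounded by $1$, with total variance at most $W_i$. As $H\ge\tau^2$, Bernstein's inequality gives
$$\Pr\bigl(|(\phi-\psi)[J]|>H/2\bigr)\le2e^{-\tau^{3/2}/12}.$$
A union bound over $J$ again leaves failure probability $o(1)$. By (7), $i$ is accurate with probability $1-o(1)$.

**Step 4: the cyclic cover.** Let $\Gamma$ have vertex set
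$$\mathbb P^1(\mathbb F_p)\times\mathbb Z/20H\mathbb Z,$$
and call the second coordinate the *height*. For each edge $e$ of $X$ from $x$ to $y$, and each height $z$, put an edge with the same label from $(x,z)$ to $(y,z+\phi(e))$. Then $\Gamma$ is a covering graph of $X$, so it is folded. It has $20H(p+1)\le60NH$ vertices.

Choose $z_1,\dots,z_k\in\{1,\dots,H\}$ uniformly, independently of each other and of all earlier choices. Lift $\gamma_i$ to the path $\widetilde\gamma_i$ whose height is $z_i$ immediately after it has read $w_{P_i^-}$. Along an interval $J\subseteq P_i$, the height changes by $\phi[J]$.

Suppose $i$ is accurate. The middle interval $P_i^0$ has no marked positions. So by (6), both endpoints of every edge in the middle part of $\widetilde\gamma_i$ have height in
$$[-H,2H]\pmod{20H}.$$
Each of $P_i^-$ and $P_i^0\cup P_i^+$ has exactly $R$ marked positions, and $\theta R=10H$. So by (6), the initial and terminal vertices of $\widetilde\gamma_i$ have height in
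$$[9H,12H]\pmod{20H}.$$
These two ranges are disjoint. Thus the first or last edge of an accurate path never lies in the middle part of an accurate path.

Call $i$ *blocked* if, for some $j\ne i$, the first or last edge of $\widetilde\gamma_i$ is used by $\widetilde\gamma_j$ at a position in $P_j^-\cup P_j^+$. Fix an end position $t$ of $P_i$ and a position $u$ of $P_j$. Equality of the lifted edges requires $e_t=e_u$, which has probability at most $1/N$. Given all other choices, it then holds for at most one value of $z_j$. Therefore
$$\Pr(i\text{ is blocked})\le\frac{2\cdot k\cdot2KR}{NH}\le\frac{4K^3}{H}=\frac4{\tau^2}.$$

The expected number of accurate, unblocked indices is thus $(1-o(1))k$. Fix an outcome with at least $k/2$ of them, and keep only their paths.

Consider the first or last edge of a retained path $\widetilde\gamma_i$. It is not repeated in that path, by $\mathcal S_i$. It is not in the middle part of another retained path, by the height ranges. It is not in an outer part of another retained path, because $i$ is unblocked. Hence the corresponding step is private. ∎

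## 5. Proofs of the main results

*Proof of Theorem 1.* A simple path reading $w$ is a folded graph, so $D(w)\le L+1$. By adjusting $C$, we may therefore assume that $L$ is large. We use the parameters of Section 4.

**Choosing the pieces.** Partition $[1,L]$ into $\lceil L/\ell\rceil$ intervals of length at most $\ell$, called *windows*. Partition each window into at most $K$ intervals of length at most $KR$, called *blocks*. A block is *rich* if it contains at least $R$ free positions.

In each window with at least two rich blocks, mark the first $R$ free positions of the first rich block and the last $R$ free positions of the last rich block. Let $P^-$ and $P^+$ be the intervals spanned by these two sets, and let $P^0$ be the interval between them. This defines a piece.

In such a window, all free positions outside the piece lie in blocks that are not rich, so there are at most $KR$ of them. A window with at most one rich block has at most $2KR$ free positions altogether. Hence the number of free positions that lie outside the pieces, or are endpoints of pieces, is
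$$O\bigl(KR\lceil L/\ell\rceil\bigr)=O(L/K). \tag{8}$$

If there are no pieces, Lemma 5 with $I=[1,L]$ and $(\ast)$ give $D(w)=O(L\tau/K)$, which suffices.

Otherwise, take the endpoints of the pieces as the cuts in Lemma 3. All cuts are free positions. The intervals $I_j$ with $j$ odd are the pieces. Call those with $j$ even *gaps*. The gaps are pairwise disjoint, and they include the first and last intervals $I_0$ and $I_r$.

**The gaps.** Apply Lemma 5 to each gap, using a separate graph for each. By (8), these graphs have $O(L\tau/K)$ vertices in total. All their steps at cuts are private.

**The pieces.** By (2), the number of pieces is at most
$$\lceil L/\ell\rceil\le NK^4/\ell=K^2N/R,$$
where we use that $NK^4/\ell$ is an integer. Apply Proposition 6, remove the pieces it accommodates, and repeat with a new graph. After $O(\tau)$ rounds no piece remains. The graphs used have
$$O(NH\tau)=O(NK^3\tau^3)=O(L\tau^3/K)$$
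vertices in total.

**Splicing.** Take the disjoint union of all these graphs. Every step at a cut is private, and the first and last gaps lie in different components. Lemma 3 gives
$$D(w)=O(L\tau^3/K)=O\bigl(L^{24/25}\tau^{17/5}\bigr).$$
This proves the first assertion.

Now let $w$ be a shortest law of $S_n$, of length $L=\alpha(n)\ge2$. If $L\ge n^2$, the second assertion is immediate. Otherwise
$$n<D(w)\le CL^{24/25}(2\log n)^4,$$
so $L=\Omega\bigl(n^{25/24}(\log n)^{-25/6}\bigr)$. This proves the second assertion. ∎

*Proof of Corollary 2.* A law of length $L$ involves at most $L$ variables. Let $j=\lceil\log_2L\rceil$, and consider the $2^j$ elements $uab^{-1}u^{-1}$, where $u$ ranges over the positive words of length $j$.

These elements freely generate a subgroup of $F$. To see this, take the binary tree of positive words of length at most $j$, and join each leaf to its own new vertex by an $a$-edge and a $b$-edge. This graph is folded, so its fundamental group embeds in $F$ [11], and the listed elements are the images of a basis.

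Substituting distinct elements of this list for the variables gives a nontrivial two-variable law of length at most $(2j+2)L$. Hence $(2j+2)L\ge\alpha(n)$. Either $L\ge n^2$ or $j=O(\log n)$, and Theorem 1 gives the result. ∎
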